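# Integrating stability conditions over a surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** A holomorphic family of Bridgeland stability conditions on a perverse schober over a Riemann surface is expected to integrate to a stability condition on the Fukaya category with coefficients. We prove this for arbitrary coefficient categories, on surfaces with convex boundary and tame singular points. As a consequence, in every ADE type the period map of the generic meromorphic Hitchin base lifts to the space of stability conditions. The main tool is a Schwarz lemma that derives the support property from bounds on phases.

## 1. Introduction

### Previous results

Bridgeland–Smith [BS] and Haiden–Katzarkov–Kontsevich [HKK] construct stability conditions from quadratic differentials. Christ–Haiden–Qiu [CHQ] unify many such results using perverse schobers. They work with the subcategory generated by arcs labelled by a single object of the fibre, so the geometry is still that of one quadratic differential.

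These are special cases of a programme suggested by Kontsevich: any holomorphic family of stability conditions on a schober should integrate to a stability condition on its Fukaya category. Haiden–Katzarkov–Simpson [HKS] made this a conjecture, with spectral networks as the semistable objects. Their motivating example is the Hitchin base of $SL_n$, studied in [GMN, Sm]. See also [HKKP, §1.2].

Beyond quadratic differentials, the best results I know are the following.

- [HKS] proves the conjecture for constant $A_2$ coefficients on a triangle and on a regular hexagon.
- Aravena–Liu–Tevelev [ALT] construct stability conditions on tensor products of a smooth proper category with quiver categories. In type $A$ this is a disc with constant coefficients.
- Wu [Wu] treats certain polynomial cubic differentials. A global correspondence is listed as open even for polynomial cubic differentials of degree three [KT].

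### New results

The terms below are defined in §3 and §5. Holomorphic families are positive, and tameness is vacuous when $B=\varnothing$.

**Theorem A.** *Let $S$ be a compact connected oriented surface with non-empty boundary, and let $M\subset\partial S$ be finite, possibly empty. Take a perverse schober on $S$ with singular set $B$, and a positive family of stability conditions on it with central charge one-form $Z$. Assume that the family is tame at $B$ and convex along $\partial S\setminus M$.*

*Then the family determines a stability condition on the Fukaya category $\mathcal F(S,M)$, with central charge $X\mapsto\int_{[X]}Z$ and with the support property. Up to a class-preserving equivalence, it is independent of the choices in its construction.*

Let $C$ be a compact Riemann surface and $D>0$ a divisor. Fix an ADE root system with Cartan algebra $\mathfrak h$, Weyl group $W$ and degrees $d_i$. Let
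$$\mathcal B\subset\bigoplus_i H^0\big(C,K_C(D)^{d_i}\big)$$
be the open set where the discriminant has only simple zeros, none on $D$. A point $u\in\mathcal B$ is a multivalued $\mathfrak h$-valued one-form $\lambda_u$. In type $A_{n-1}$ it is a smooth, simply branched spectral curve of degree $n$.

In §6 we attach to $u$ a schober whose fibre is the 2-Calabi–Yau category of the given type. Its Fukaya category $\mathcal F_u$ is the schober model of the compact Fukaya category of the associated Calabi–Yau threefold over $C\setminus D$.

**Theorem B.** *Every $u\in\mathcal B$ determines a stability condition on $\mathcal F_u$ whose central charge is given by the periods of $\lambda_u$. These form a holomorphic map $\widetilde{\mathcal B}\to\operatorname{Stab}(\mathcal F_{u_0})$, defined on the whole universal cover, which lifts the period map.*

Theorem C in §5 relates these stability conditions to networks. Spectral networks lying on a spine are semistable. For holomorphic families, the class of every semistable object is carried by a measured spectral network of its phase.

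Theorem A is the existence part of the conjecture, for the ribbon graph model of the Fukaya category used in [CHQ]. I do not prove that every semistable object is a *finite* network. Nor do I treat closed surfaces, or compare this model with the Novikov and Floer categories of [HKS, Sm].

### Method

We pull back stability conditions along functors that move phases by less than $1$. This extends the ideas of inducing [Po, MMS] and gluing [CP], and is related to [BLMS, Prop. 5.1]. The Schwarz lemma shows that existence of such a pullback is invariant under deformation. We then build the surface one triangle at a time. For trivial coefficients, a different cut-and-glue method is due to Takeda [Ta].

## 2. Pulling back stability conditions

Categories are stable $\infty$-categories and functors are exact. Superscripts $L,R$ denote adjoints. Each category has a class map from $K_0$ to a lattice, and stability conditions $\sigma=(Z_\sigma,\mathcal P_\sigma)$ satisfy the support property. Functors along which we pull back come with compatible maps of lattices.

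Write $\sigma\langle a\rangle$ for $\sigma$ with all phases raised by $a$, and $t\sigma$ for $\sigma$ with its charge scaled by $t>0$. Following Li [Li], we order stability conditions:

- $\sigma\le\tau$ means $\mathcal P_\sigma(>\phi)\subset\mathcal P_\tau(>\phi)$ for all $\phi$;
- $\sigma\prec\tau$ means $\sigma\langle\epsilon\rangle\le\tau$ for some $\epsilon>0$.

The distance between slicings satisfies $d(\sigma,\tau)\le a$ exactly when $\sigma\langle-a\rangle\le\tau\le\sigma\langle a\rangle$. We use two standard facts.

**(S1)** The map $\sigma\mapsto Z_\sigma$ is a local homeomorphism, and $d$ is continuous. Two stability conditions with equal charges and distance $<1$ are equal [Br1, Thm. 1.2, Lem. 6.4].

**(S2)** Let $Q$ be a quadratic form that is non-negative on $\sigma$-semistable classes and negative definite on $\ker Z_\sigma$. Consider the charges on whose kernel $Q$ is negative definite. Their connected component containing $Z_\sigma$ is covered by a neighbourhood of $\sigma$, throughout which $Q\ge0$ on semistable classes [Ba, Thm. 1.2].

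**Lemma 2.1.** *Let $\sigma_t$, $t\ge0$, be a path with $C^1$ charges. If $\operatorname{Im}(\dot Z_t/Z_t)\ge\pi c$ on all $\sigma_t$-stable objects, then $\sigma_0\langle ct\rangle\le\sigma_t$. The same holds with both inequalities reversed.*

*Proof.* By rotating, assume $c=0$. The hypothesis passes to semistable objects.

First suppose that $d(\sigma,\sigma')\le\delta<1/4$ and that $\arg(Z'/Z)\ge0$ on $\sigma$-semistable objects. We claim $\sigma\le\sigma'$. Otherwise some $X\in\mathcal P_\sigma(\phi)$ has a last $\sigma'$-factor $Y$ of phase $\psi\in[\phi-\delta,\phi)$. This $Y$ is an extension of $X$ and an object of $\mathcal P_{\sigma'}(>\psi+1)$, so it lies in $\mathcal P_\sigma[\phi,\phi+\delta]$. Then $Z'(Y)$ has phase in $[\phi,\phi+2\delta]$, a contradiction.

The support constant is locally uniform by (S2). Hence $\sigma_t\langle-o(h)\rangle\le\sigma_{t+h}$, locally uniformly in $t$. Subdivide the path and let $h\to0$. The reversed statement is dual. ∎

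**Lemma 2.2 (Schwarz lemma).** *Let $\sigma_s$, $|s|<1$, be a continuous family with charges $Z_s=Z+sV$.*

*(a) We have $|V|\le|Z|$ on $\sigma_0$-semistable objects.*

*(b) If $d(\sigma_s,\sigma_{s'})\le\delta<1$ for all $s,s'$, the family extends to a strictly larger disc.*

*Proof.* Let $K_s\subset\mathbb C$ be the closure of the set of points $-Z(X)/V(X)$, where $X$ is $\sigma_s$-semistable and $V(X)\neq0$. By the support property, $\operatorname{dist}(s,K_s)$ is locally bounded away from $0$.

We first show:

(†) *If an open round disc $D'\ni s$ misses $K_s$, then $D'$ lifts to $\operatorname{Stab}$ through $\sigma_s$. For this lift, $D'$ misses $K_{s'}$ for every $s'\in D'$.*

Let $D'$ have centre $c$ and radius $R$. On $\sigma_s$-semistable objects we have $|Z_c|\ge R|V|$, and hence $|Z_s|\le2|Z_c|$. For $R'<R$ and small $\epsilon>0$, the form $|Z_c|^2-R'^2|V|^2-\epsilon\|\cdot\|^2$ is therefore non-negative on these objects. It is negative definite on $\ker Z_{s'}$ whenever $|s'-c|\le R'$. Applying (S2) and letting $R'\to R$ proves (†).

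Put $r=\operatorname{dist}(0,K_0)$. If $r>1$, both assertions follow from the definition of $r$ and (†). So assume $r\le1$, and choose $x\in K_0$ with $|x|=r$.

For $|s|<r$, the set $K_s$ misses the open disc of radius $r$, by (†). It also contains $x$. Otherwise it would miss some round disc containing $0$, $s$ and $x$, and (†) would give $x\notin K_0$. If $r<1$, letting $s\to x$ contradicts the local bound on $\operatorname{dist}(s,K_s)$. This proves (a).

For (b) we may assume $r=1$ and $x=1$. Choose $\theta>0$ with $\delta+\theta/2\pi<1$, and put $s_\pm=\varrho e^{\pm i\theta/2}$ with $\varrho<1$. Note that $\operatorname{Re}\frac{s}{s-y}\le\frac12$ whenever $|s|<|y|$. Lemma 2.1, applied along the clockwise arc from $s_+$ to $s_-$, and the hypothesis of (b) give
$$\mathcal P_{s_+}(\phi)\subset\mathcal P_{s_-}[\phi-\theta/2\pi,\ \phi+\delta].$$
This interval has length $<1$. Therefore
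$$\arg\frac{s_--y}{s_+-y}\in[-\theta/2,\ \pi\delta]\qquad\text{for all }y\in K_{s_+}.$$
For $y=1$ and $\varrho\to1$, the argument tends to $\pi-\theta/2>\pi\delta$. This is a contradiction. ∎

**Definition 2.3.** Let $\pi:\mathcal C\to\mathcal D$ be a functor, and let $\rho$, $\tau$ be stability conditions on $\mathcal C$, $\mathcal D$.

- $\pi$ has *amplitude* $\le\delta$ if $\pi\mathcal P_\rho(\phi)\subset\mathcal P_\tau[\phi-\delta,\phi+\delta]$ for all $\phi$.
- $\rho$ is the *pullback* $\pi^*\tau$ if $Z_\rho=Z_\tau\circ\pi$ and $\pi$ has amplitude $\le\delta$ for some $\delta<1$.
- $\pi$ is *straight* if this holds with $\delta=0$.
- $(\pi,\tau)$ is *controlled*, with constant $\delta<1$, if $\pi$ has both adjoints and $\pi\pi^L\mathcal P_\tau(>\phi)\subset\mathcal P_\tau(>\phi-\delta)$ for all $\phi$.

Being controlled is an open condition on $\tau$, and it does not involve $\rho$.

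**Lemma 2.4.** *(a) If $\rho=\pi^*\tau$, then for every interval $I$*
$$\pi X\in\mathcal P_\tau(I)\ \Longrightarrow\ X\in\mathcal P_\rho(I).\tag{$*$}$$

*(b) The pullback is unique. It exists for an open set of $\tau$, and depends continuously on $\tau$.*

*(c) If $(\pi,\tau)$ is controlled with constant $\delta$ and $\rho$ satisfies $(*)$, then $\pi$ has amplitude $\le\delta$.*

*Proof.* (a) Let $A\to X\to Y$ be the triangle in which $A$ is the first Harder–Narasimhan factor, of phase $\psi$. Suppose $\pi X\in\mathcal P_\tau(<\psi)$. Since also $\pi Y[-1]\in\mathcal P_\tau(<\psi)$, we get $\pi A\in\mathcal P_\tau(\psi-1,\psi)$. This is incompatible with $Z_\rho(A)=Z_\tau(\pi A)$. The last factor is treated dually.

(b) By (a), two pullbacks have distance $<1$. All three claims now follow from (S1).

(c) By $(*)$, $\pi^L\mathcal P_\tau(>\phi)\subset\mathcal P_\rho(>\phi-\delta)$. By adjunction, $\pi$ raises phases by at most $\delta$. The right adjoint $\pi\pi^R$ of $\pi\pi^L$ raises phases by at most $\delta$, and the dual argument gives the other bound. ∎

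**Theorem 2.5.** *Among the $\tau$ for which $(\pi,\tau)$ is controlled, those for which $\pi^*\tau$ exists form a union of connected components.*

*Proof.* It remains to prove closedness. Let $\tau_0$ be a limit point. Choose a small coordinate ball around it, on which the constant $\delta$ is uniform and slicings differ by at most $\epsilon$, with $\delta+\epsilon<1$. By Lemma 2.4(a),(c), any two pullbacks over this ball have distance at most $\delta+\epsilon$.

Take $\tau_1$ very near $\tau_0$ that admits a pullback. In the complex line through $\tau_0$ and $\tau_1$, take the largest open disc centred at $\tau_1$ over which pullbacks exist. Suppose its closure lies in the ball. By Lemma 2.2(b), the family of pullbacks extends past that closure. The amplitude stays below $1$ on a slightly larger disc, which contradicts maximality. So the disc reaches the edge of the ball, and contains $\tau_0$. ∎

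**Corollary 2.6.** *Suppose that $((\pi',\pi''),(\tau',\tau''))$ is controlled and that $\pi'^*\tau'$ exists. Then $(\pi',\pi'')^*(\tau',t\tau'')$ exists for all $t>0$, and tends to $\pi'^*\tau'$ as $t\to0$.*

*Proof.* Apply the proof of Lemma 2.4(c) to the adjoints of $\pi''$, using $(*)$ for $\pi'$. It shows that $\pi''$ has amplitude $<1$ from $\pi'^*\tau'$ to $\tau''$. So (S1) gives the pullback for small $t$, and Theorem 2.5 gives it for all $t$. ∎

**Corollary 2.7 (sums).** *Let $\sigma_1,\dots,\sigma_n$ have pairwise distances $<1$. There is a unique stability condition $\sum\sigma_i$ with charge $\sum Z_i$ and distance $<1$ from each $\sigma_i$. If $\alpha\le\sigma_i\le\beta$ for all $i$, then $\alpha\le\sum\sigma_i\le\beta$. If $\sigma_1\prec\sigma_2$, then $\sigma_1\prec\sigma_1+\sigma_2\prec\sigma_2$.*

*Proof.* Apply Corollary 2.6 and $(*)$ to the diagonal $\mathcal C\to\mathcal C^n$. For the last claim, write $\sigma_1+\sigma_2=\sigma_1\langle\epsilon\rangle+\sigma_2'$, where $\sigma_2'$ is a small deformation of $\sigma_2$. For small $\epsilon$, both summands are $\ge\sigma_1\langle\epsilon\rangle$. The other inequality is symmetric. ∎

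The following elementary gluing, in the spirit of [CP], supplies starting points for Theorem 2.5.

**Lemma 2.8.** *Let $a,c:(\mathcal D,\tau)\to(\mathcal E,\sigma)$ be functors, where $a$ does not lower phases and $c$ does not raise them. Let $\mathcal C$ be the category of pairs $(X,\,f:aX\to cX)$, with the lattice of $\mathcal D$. Then $\mathcal C$ has a stability condition for which the forgetful functor to $\mathcal D$ is straight.*

*Proof.* The space $\operatorname{Map}(aX,cY)$ is contractible for $X\in\mathcal P_\tau(>\phi)$ and $Y\in\mathcal P_\tau(\le\phi)$. So truncations lift to $\mathcal C$, and the required Hom groups vanish. ∎

**Lemma 2.9.** *Let $\rho=\pi^*\tau$, where $\pi:\mathcal C\to\mathcal D$ has a left adjoint, and put $N=\operatorname{cone}(\mathrm{id}\to\pi\pi^L)$. Let $L_1:\mathcal E\to\mathcal D$ be fully faithful with left adjoint $a$, and put $L_2=NL_1$. Assume:*

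- *$L_i$ is straight from $\sigma_i$ to $\tau$, where $\sigma_2\prec\sigma_1\prec\sigma_2\langle1\rangle$;*
- *$N$ inverts the unit $U\to L_1aU$ whenever $U$ is a subobject of some $L_1E$ in a heart $\mathcal P_\tau(\phi,\phi+1]$.*

*Then $\pi^LL_1$ is straight from $\sigma_1+\sigma_2$ to $\rho$.*

*Proof.* After rotating, let $E$ be $(\sigma_1+\sigma_2)$-semistable of phase $0$. Then $E\in\mathcal P_{\sigma_1}(0,1)\cap\mathcal P_{\sigma_2}(-1,0)$. Put $X=\pi^LL_1E$. The triangle $L_1E\to\pi X\to L_2E$ shows that $Z_\rho(X)=(Z_1+Z_2)(E)>0$ and $X\in\mathcal P_\rho(-1,1)$.

Let $A\to X\to Y$ be the truncation into phases $>0$ and $\le0$. It suffices to show $\operatorname{Im}Z_\rho(Y)\ge0$. Indeed, this forces $A=0$, and then $X\in\mathcal P_\rho(0)$.

By the amplitude bound and the triangle, $\pi A$ and $\pi Y$ lie in $\mathcal P_\tau(-1,1)$. Write $(\cdot)^+$ and $(\cdot)^-$ for the parts of phase $>0$ and $\le0$, and put $U=(\pi A)^+$. In the heart $\mathcal P_\tau(0,1]$ there is an exact sequence
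$$0\to U\to L_1E\to(\pi Y)^+\to(\pi A)^-[1]\to L_2E[1]\to(\pi Y)^-[1]\to0.$$

Let $E'$ be the part of $\operatorname{cone}(aU\to E)$ of $\sigma_2$-phase $\le0$. By adjunction, $aU\in\mathcal P_{\sigma_1}(>0)$. So the fibre of $E\to E'$ also lies in $\mathcal P_{\sigma_1}(>0)$. It follows that
$$E'\in\mathcal P_{\sigma_1}(0,1]\cap\mathcal P_{\sigma_2}(-1,0]\cap\mathcal P_{\sigma_1+\sigma_2}[0,1].$$
Moreover $L_1E'$ is a quotient of $L_1E/U$. Hence $\operatorname{Im}Z_\tau((\pi Y)^+)\ge\operatorname{Im}Z_1(E')$.

The composite $\pi^LU\to X\to Y$ vanishes, because its adjoint does. So the composite $L_2aU\simeq NU\to L_2E\to(\pi Y)^-$ factors through $U[1]$, and therefore vanishes. Thus $(\pi Y)^-[1]$ is a quotient of $L_2E'[1]$. Hence $\operatorname{Im}Z_\tau((\pi Y)^-)\ge\operatorname{Im}Z_2(E')$.

Adding the two inequalities gives $\operatorname{Im}Z_\rho(Y)\ge\operatorname{Im}(Z_1+Z_2)(E')\ge0$. ∎

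**Corollary 2.10.** *Let $a:\mathcal C\to\mathcal E$ have fully faithful adjoints, and let $\rho'=(\mathrm{id},a)^*(\rho,\tau)$. If $a^L$ is straight from $\sigma$ to $\rho$ and $\sigma\prec\tau\prec\sigma\langle1\rangle$, then $a^L$ is straight from $\sigma+\tau$ to $\rho'$. The same holds for $a^R$ when $\tau\prec\sigma\prec\tau\langle1\rangle$.*

*Proof.* Apply Lemma 2.9 with $L_1E=(0,E)$, so that $L_2E=(a^LE,0)$. For $a^R$, pass to opposite categories. ∎

## 3. Schobers on triangulated surfaces

### The Fukaya category

Let $B$ be a finite set of interior points of $S$. We describe a *perverse schober* by its parallel transport, as in [Ch2]. It consists of:

- a local system $\mathcal E$ of categories on the bundle of tangent lines of $S\setminus B$, in which a counterclockwise half-turn acts by $[1]$;
- for each $b\in B$, a spherical functor $F_b:\Phi_b\to\mathcal E_\ell$, where $\ell$ is a radial line near $b$. Carrying the radial line once counterclockwise around $b$ must act by $\operatorname{cone}(\mathrm{id}\to F_bF_b^L)[1]$.

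At all other points put $\Phi=0$. We fix class maps compatible with transport. Their lattices form a local system $\Lambda$ on $S\setminus B$. The class map of $\Phi_b$ is defined through $F_b$.

A *spine* is an embedded graph $G$ onto which $S$ deformation retracts, with $M\cup B$ among its vertices. An object $X$ of $\mathcal F(S,M)$ consists of:

- a label $X_e\in\mathcal E_e$ on each edge $e$ of $G$;
- at each vertex $v$, a filtered object whose graded pieces are the incident labels in clockwise order, starting from the boundary if $v\in M$;
- for $v\notin M$, an object $A_v\in\Phi_v$ and an identification of the total object at $v$ with $F_vA_v$.

For $v\in M$, the total object is the *stalk* $\operatorname{st}_vX$.

This is the category of global sections of the schober on $G$, with an external edge at each point of $M$. Up to equivalences commuting with the stalks, it does not depend on $G$ or on the starting edges [Ch1; CHQ, §4.2, §4.4]. We use the class map
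$$[X]=\sum_e e\otimes[X_e]\in H_1^{BM}(S\setminus(M\cup B);\Lambda).$$

### Triangle data

Let $T$ be a simplicial triangulation of $S$ in which the points of $B$ are vertices with disjoint closed stars. We compare the categories on different edges by turning through the corners of triangles. *Triangle data* are stability conditions $\sigma_e$ on the categories $\mathcal E_e$, one for each edge, satisfying three conditions.

**(T1)** For each triangle with counterclockwise vertices $q,r,p$, comparing through the corners at $q$ and $r$,
$$\sigma_{pr}\prec\sigma_{qr}\prec\sigma_{qp}\prec\sigma_{pr}\langle1\rangle,\qquad Z_{qr}=Z_{qp}+Z_{pr}.$$
The inequalities say that turning counterclockwise through any corner raises phases.

**(T2)** If $g,g'$ are the first and last edges at a boundary vertex, in counterclockwise order, then $\sigma_{g'}\le\sigma_g\langle2\rangle$. The vertex is called *convex* if $\sigma_{g'}\le\sigma_g\langle1\rangle$.

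**(T3)** For each $b\in B$, the pullback $F_b^*\sigma_e$ exists for some edge $e$ at $b$, possibly after a deformation of the data on the star of $b$ that preserves (T1).

By (T1), the charges $Z_e$ define a central charge on homology.

**Lemma 3.1.** *The data on a triangle extend to a continuous family $\sigma_\xi$, indexed by the universal cover of the non-zero vectors in its plane. The charge $Z_\xi$ is linear in $\xi$, and $\sigma_\xi\prec\sigma_\eta$ whenever $\arg\xi<\arg\eta$.*

*Proof.* Between consecutive side vectors $\xi_i,\xi_{i+1}$, put $\sigma_{s\xi_i+t\xi_{i+1}}=s\sigma_{\xi_i}+t\sigma_{\xi_{i+1}}$. Suppose $\eta$ lies strictly between $\xi$ and $\xi_{i+1}$ in this cone. By uniqueness of sums, $\sigma_\eta$ is a positive combination of $\sigma_\xi$ and $\sigma_{\xi_{i+1}}$. Now apply Corollary 2.7. ∎

In particular, every linear subdivision of $T$ inherits triangle data.

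### Collapses

A *collapse* removes a triangle together with one of its boundary edges. The opposite vertex is the *apex*. If the apex was already on the boundary, we split it into two vertices.

A *piece* $P$ is the result of a sequence of collapses of $S$. It is a disjoint union of bordered surfaces and segments. The two sides of a segment count as boundary edges. Boundary edges are oriented with $P$ on their left. Write $\mathcal F(P)$ for the Fukaya category with all boundary vertices marked. A point of $B$ that has reached the boundary is treated like any other marked point.

Consider a collapse from $P$ to $P'$ of the triangle $qrp$, through the edge $e:q\to r$. It exposes boundary edges $e_1:q\to p_1$ and $e_2:p_2\to r$. Identify the three edge categories as in (T1). Let $a$ and $c$ be the stalks at $p_1$ and $p_2$, read on $e_1$ and $e_2$ respectively. Using a spine of $P'$, the definition gives
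$$\mathcal F(P)=\begin{cases}\{(X\in\mathcal F(P'),\ f:aX\to cX)\}&\text{if }p_1\ne p_2,\\ \{(X\in\mathcal F(P'),\ A\in\Phi_p,\ aX\simeq F_pA)\}&\text{if }p_1=p_2.\end{cases}\tag{3.1}$$
In the first case $\operatorname{st}_p=\operatorname{fib}f$. Let $\pi:\mathcal F(P)\to\mathcal F(P')$ be the forgetful functor. It is injective on lattices.

**Lemma 3.2.** *Each boundary edge $e:q\to r$ of a piece has a fully faithful functor $L_e:\mathcal E_e\to\mathcal F(P)$ with*
$$\operatorname{st}_r\dashv L_e\dashv\operatorname{st}_q,\qquad [L_eE]=e\otimes[E].$$
*Its other stalks vanish. For a collapse as above, put $L_i=L_{e_i}$. Then $\pi$ has both adjoints, $\pi L_g=L_g$ for $g\ne e$, and*
$$L_e\simeq\pi^LL_1,\qquad\operatorname{cone}(\mathrm{id}\to\pi\pi^L)\simeq L_2\,a.\tag{3.2}$$

*Proof.* For a segment all these functors are the identity. We proceed by induction.

Suppose $p_1\ne p_2$. No edge joins these vertices, so $aL_2=cL_1=0$. Therefore $\pi^LX=X\oplus L_2aX$, with $f$ the inclusion, and $\pi^RX=X\oplus L_1cX$, with $f$ the projection. In particular $\pi^LL_1\simeq\pi^RL_2$.

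Suppose $p_1=p_2$. Put $F=F_p$ and $u=\operatorname{cone}(\mathrm{id}\to FF^L)$. The monodromy condition gives $a\simeq uc$, so $a^L\simeq L_2u^{-1}$. The object $\pi^LX$ consists of $F^LaX$ together with the pushout of
$$X\leftarrow a^LaX\to a^LFF^LaX.$$
The right adjoint is dual. This gives the cone in (3.2), and hence a map $\pi^LL_1\to\pi^RL_2$. On $\Phi_p$ this is the canonical map $F^L\to F^Ru$, which is invertible because $F$ is spherical [AL]. On $\mathcal F(P')$ its cone lies in the image of $L_1$ and is killed by $a$, so it vanishes.

In both cases put $L_e=\pi^LL_1\simeq\pi^RL_2$, and extend the other $L_g$ by $f=0$ or $A=0$. The adjunctions follow from (3.1). ∎

## 4. The discrete integration theorem

We say that a stability condition on $\mathcal F(P)$ has *straight boundary* if each $L_e$ is straight from $\sigma_e$. In that case, let $g,g'$ be the first and last edges at a boundary vertex $v$. Adjunction gives
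$$\operatorname{st}_v\mathcal P(\phi)\subset\mathcal P_{\sigma_g}(\le\phi)\cap\mathcal P_{\sigma_{g'}}(\ge\phi).\tag{4.1}$$

**Lemma 4.1.** *Let $\rho$ have straight boundary and the central charge defined by the $Z_e$.*

*(a) If $v$ is convex, then $\rho$ restricts to $\ker\operatorname{st}_v$.*

*(b) If $P$ is a disc triangulated as a cone with vertex $o$, then $\rho$ is the pullback of $(\sigma_{ov})_{v\ne o}$ along the stalks. In particular, $\rho$ is unique.*

*Proof.* (a) If $\operatorname{st}_vX=0$, then $\operatorname{st}_v(X_{>\phi})\simeq\operatorname{st}_v(X_{\le\phi})[-1]$. By (4.1), the $\sigma_{g'}$-phases of this object are both $>\phi$ and $\le\phi$. So it vanishes.

(b) Both $\sigma_g$ and $\sigma_{g'}$ have distance $<1$ from $\sigma_{ov}$, so (4.1) bounds the amplitude. The charges agree because the edges at $o$ form a spine. ∎

**Theorem 4.2.** *Fix triangle data and a piece $P$. Along any sequence of collapses from $P$ to a union of segments, the successive pullbacks of $\prod\sigma_e$ exist. The resulting stability condition $\sigma_P$ has straight boundary and depends continuously on the data. It is independent of the sequence, up to an equivalence preserving stalks and classes.*

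*Proof.* Continuity follows from Lemma 2.4(b). We prove the rest by induction on the number of triangles. Steps 1 and 2 find one collapse for which the pullback exists and has straight boundary. Step 3 compares it with every other collapse.

**Step 1: a collapse with apex $p\notin B$.** We move $p_1$ and $p_2$ to the midpoint of $qr$, glue there, and move back.

In the plane of the triangle put
$$\xi_1=p-q,\qquad\xi_2=r-p,\qquad\mu=\tfrac12(\xi_2-\xi_1),$$
with $\arg\xi_1-\pi<\arg\mu<\arg\xi_2<\arg\xi_1$. Let $g$ be the first edge at $p_1$, so that $a^L=L_g$ and $a^R=L_1$.

Turning from $g$ to $e_2$ around $p$ raises phases by at most $2$. This holds by (T2) if $p\in\partial S$, and otherwise because a full turn acts by $[2]$. Therefore
$$\sigma_\mu\langle-1\rangle\prec\sigma_{\xi_2}\langle-1\rangle\le\sigma_g\le\sigma_{\xi_1}\prec\sigma_\mu\langle1\rangle.$$
Since $\sigma_{P'}$ has straight boundary, $((\mathrm{id},a),(\sigma_{P'},\sigma_\mu))$ is controlled. Corollary 2.6 gives a path $(\mathrm{id},a)^*(\sigma_{P'},t\sigma_\mu)$, $0\le t\le1$, starting at $\sigma_{P'}$. Along it, $L_1$ is straight from $\sigma_{\xi_1+t\mu}$ by Corollary 2.10.

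If $p_1=p_2$, then $c=a[-1]$, and the same corollary makes $L_2$ straight from $\sigma_{\xi_2-t\mu}$. If $p_1\ne p_2$, the two boundary functors at $p_2$ are killed by $a$, so they stay straight by $(*)$. We then continue the path by the symmetric construction, using $c$ and $\sigma_\mu\langle1\rangle$.

In both cases we obtain a path starting at $\sigma_{P'}$. Along it, $L_1$ and $L_2$ are straight from stability conditions lying between $\sigma_{\xi_2}$ and $\sigma_{\xi_1}$. Hence $L_2a$ lowers phases by at most $d(\sigma_{\xi_1},\sigma_{\xi_2})<1$. By (3.2), $\pi$ is controlled along the whole path.

At the end of the path, both $L_i$ are straight from $\frac12\sigma_e$. So $a$ does not lower phases and $c$ does not raise them. The pullback exists there, by Lemma 2.8 if $p_1\neq p_2$, and by the argument of Lemma 4.1(a) if $p_1=p_2$. By Theorem 2.5, $\pi^*\sigma_{P'}$ exists.

The functor $L_e$ is straight by Lemma 2.9 and (3.2). The other boundary functors are straight by $(*)$.

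**Step 2: every collapse has its apex in $B$.** Take a component of $P$ containing a triangle. No point of $B$ lies on its boundary, since a boundary edge at such a point would give an apex outside $B$. Consecutive boundary edges have the same apex, because the stars are disjoint. So the component is the full star of some $b\in B$, and we may assume it is all of $P$.

Number the edges at $b$ clockwise, starting with the edge in (T3), so that $\sigma_1\succ\dots\succ\sigma_m$. Objects are diagrams
$$0=Y_0\to Y_1\to\dots\to Y_m=FA.$$
Put $\pi_0=A$. The functors $\pi_j=Y_j/Y_{j-1}$, $j\ge1$, are the stalks. All have both adjoints. The left adjoints are as follows.

- $\pi_0^LA$ has $Y_j=0$ for $j<m$.
- $\pi_1^LE$ has $Y_1=\dots=Y_{m-1}=E$ and $A=F^LE$.
- For $j\ge2$, $\pi_j^LE$ has $Y_{j-1}=E[-1]$ and all other entries zero.

So $\pi_j\pi_j^L=\mathrm{id}$, and the only other non-zero composites are
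$$\pi_{j-1}\pi_j^L=[-1]\ \ (j\ge2),\quad\pi_m\pi_1^L=\operatorname{cone}(\mathrm{id}\to FF^L),\quad\pi_0\pi_1^L=F^L,\quad\pi_m\pi_0^L=F.$$
Thus $(\pi_1,\dots,\pi_m)$ is controlled whenever each corner at $b$ raises phases.

We show that the pullback of $(\sigma_j)$ along these functors exists. By Theorem 2.5 and (T3), we may assume that $\sigma_0=F^*\sigma_1$ exists. Lemma 3.1 gives a monotone path through the $\sigma_j$. Sliding $\sigma_2,\dots,\sigma_m$ along it, we may also assume that they are very close to $\sigma_1$. Then $(\pi_0,\dots,\pi_m)$ is controlled too.

The subfamily $(\pi_0,\dots,\pi_{m-1})$ stays controlled if each $\sigma_j$ is replaced by $\sigma_j\langle-jt\rangle$, for $0\le t\le1$. At $t=1$ its pullback exists by repeated use of Lemma 2.8. First adjoin the maps $\pi_j\to Y_{j-1}[1]$, measuring phases by $\sigma_j\langle-j\rangle$. Then adjoin $Y_{m-1}\to FA$, measuring by $\sigma_1\langle-1\rangle$. By Theorem 2.5 the pullback exists at $t=0$.

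By Corollary 2.6 and Theorem 2.5, the pullback of $(s\sigma_0,\sigma_1,\dots,\sigma_m)$ exists for every $s>0$. Its amplitude bound is independent of $s$, and its charge is $\sum_{j\ge1}(Z_j+sZ_1)\circ\pi_j$. For small $s$ it is therefore the pullback along $(\pi_1,\dots,\pi_m)$ of a small deformation of $(\sigma_j)$. Theorem 2.5 now gives the pullback $\rho$ for the original data.

Any collapse of the star yields a fan $P'$. By Lemma 4.1(b), $\sigma_{P'}$ is also the pullback of $(\sigma_j)$ along the stalks. By $(*)$, $\rho=\pi^*\sigma_{P'}$. So all boundary functors other than the collapsed one are straight. Varying the collapse shows that all are straight.

**Step 3: changing the first collapse.** Let $\rho=\pi^*\sigma_{P'}$ have straight boundary, and let $\tilde\pi:\mathcal F(P)\to\mathcal F(\tilde P)$ be another collapse. We show that $\rho=\tilde\pi^*\sigma_{\tilde P}$.

*Different triangles.* Performing both collapses gives one piece $P''$ and one forgetful functor $\Pi=\pi'\pi\simeq\tilde\pi'\tilde\pi$. We have $\pi'L_i=L_i$, and hence $a\pi'^L=a$. By (3.2), $\Pi\Pi^L$ is then an iterated extension of the identity and the two functors $L_2a$ belonging to the two triangles. So $(\Pi,\sigma_{P''})$ is controlled.

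Property $(*)$ is preserved by composition, so $\Pi$ has amplitude $<1$ by Lemma 2.4(c). Applying $(*)$ to $\tilde\pi'$ shows that $\tilde\pi$ has amplitude $<1$.

*The same triangle.* The triangle then has two boundary edges $e:x\to v$ and $e':v\to y$. Its third side $g$ is a boundary edge of the remainder $P_0$. Both descriptions (3.1) identify $\mathcal F(P)$ with the category of exact triangles
$$L_gE\to X'\to X\quad\text{in }\mathcal F(P_0),$$
compatibly with stalks and classes. Here $E=\operatorname{st}_v$, and $\sigma_g\prec\sigma_{e'}\prec\sigma_e\prec\sigma_g\langle1\rangle$. Collapsing $e$ remembers $X$ and $E\in\mathcal E_{e'}$. Collapsing $e'$ remembers $X'$ and $E\in\mathcal E_e$.

The inclusion of $\mathcal F(P_0)$ as $\{E=0\}$ is straight by $(*)$. Its left and right adjoints are $X$ and $X'$. So an object of $\mathcal P_\rho(\phi)$ has $X\in\mathcal P(\ge\phi)$ and $X'\in\mathcal P(\le\phi)$.

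By (4.1), $E\in\mathcal P_{\sigma_{e'}}(\le\phi)\cap\mathcal P_{\sigma_e}(\ge\phi)$. Hence $L_gE$ has phases in $[\phi-1+\epsilon,\phi-\epsilon]$ for a fixed $\epsilon>0$. The exact triangle now shows that both forgetful functors have amplitude $<1$. ∎

Write $\sigma_T$ for the result when $P=S$. Suppose that $M$ consists of boundary vertices and that all other boundary vertices are convex. By Lemma 4.1(a), $\sigma_T$ restricts to
$$\mathcal F(S,M)=\bigcap_{v\notin M}\ker\operatorname{st}_v.$$

**Proposition 4.3.** *Let $T'$ be a linear subdivision of $T$, with the inherited data. Then $\sigma_{T'}$ restricts to $\sigma_T$, up to an equivalence preserving stalks and classes.*

*Proof.* Let $Q\subset S$ be a subcomplex that is a disc. Then $S$ collapses to the union of $Q$ and some segments. Indeed, a non-empty set of triangles outside $Q$ with no free edge would have boundary $\partial Q$, which would make $S$ closed. So the triangulation inside $Q$ affects $\sigma_T$ only through $\sigma_Q$.

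First insert, one at a time, the vertices of $T'$ that lie on edges of $T$. Take $Q$ to be the union of the triangles adjacent to the edge being divided. For an interior edge, $\sigma_Q$ is unchanged by Lemma 4.1(b).

For a boundary edge, the new vertex $v$ is convex. On $\ker\operatorname{st}_v$, the functor of the old edge is an extension of the functors of its two parts, so it is straight. Lemma 4.1(b) applies again, and restriction to $\ker\operatorname{st}_v$ preserves each later pullback relation.

It remains to change the triangulation inside each triangle of $T$, keeping its boundary fixed. This changes nothing, by Lemma 4.1(b) with $o$ the barycentre. ∎

## 5. Smooth families

A *positive family* assigns continuously to each non-zero tangent vector $\xi$ of $S\setminus B$ a stability condition $\sigma_\xi=\sigma_{-\xi}$ on the category of the line $\mathbb R\xi$. We require that:

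- the charges $Z_\xi$ form a smooth closed one-form $Z$ with values in $\operatorname{Hom}(\Lambda,\mathbb C)$;
- $\sigma_\xi\prec\sigma_\eta$ whenever $\eta$ is obtained from $\xi$ by turning counterclockwise.

If $S$ is a Riemann surface and $Z$ is holomorphic, then $\sigma_{e^{i\pi a}\xi}=\sigma_\xi\langle a\rangle$ and both conditions hold. The family is *convex* along an arc of $\partial S$ if the stability condition of the tangent vector is non-decreasing in the direction of the boundary orientation.

Let $f:\Delta\to S$ be a smoothly embedded Euclidean triangle, meeting $B$ at most in a vertex. Call it *small* if there is $\epsilon>0$ such that
$$\sigma_{df_x\xi}\langle\epsilon\rangle\le\sigma_{df_y\eta}\tag{5.1}$$
for all $x,y\in\Delta\setminus f^{-1}B$ and each corner with counterclockwise sides $\xi,\eta$.

Going around the three corners shows that $\{\sigma_{df_x\xi}\}_x$ has diameter at most $1-3\epsilon$. If $Z$ is bounded on the triangle, its integral over the side $e$ in direction $\xi$ is a finite convex combination of the charges $Z_{df_x\xi}$, $x\in e$. Define $\sigma_e$ as the corresponding sum.

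By Corollary 2.7, any two such sums have distance at most $1-3\epsilon$. So by (S1), $\sigma_e$ is well defined. It varies continuously with the family, provided the periods do and $\epsilon$ is uniform. Corollary 2.7 and Stokes' theorem give (T1).

The family is *tame at $b\in B$* if $b$ is equipped with a star of small triangles, on each of which $Z$ is bounded, such that the resulting data satisfy (T3). A smooth triangulation is *adapted* if it has $M\cup B$ among its vertices, and has these stars up to midpoint subdivision.

### Proof of Theorem A

Let $T$ be adapted, and let $T_k$ be its $k$-th midpoint subdivision. Midpoint subdivision preserves side directions, so it preserves smallness. Away from the stars, positivity and compactness give smallness for large $k$.

For large $k$ the stars are disjoint. Condition (T2) holds because boundary angles tend to a half-turn. Boundary vertices outside $M$ are convex, as one sees by comparing both adjacent edges with the tangent vector at the vertex.

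On $T_{k+1}$ we have the integrated data and the data inherited from $T_k$. Interpolate between them using sums. By (5.1), this deformation preserves (T1). In particular, (T3) passes from $T_k$ to $T_{k+1}$. Theorem 4.2 and Lemma 4.1(a) now give a stability condition on $\mathcal F(S,M)$ with the required charge.

*Independence of $k$.* The interpolation preserves convexity. At an old vertex, compare with the tangent vector. At the midpoint of an edge $e$, compare with $\sigma_e$. We obtain a path in $\operatorname{Stab}\mathcal F(S,M)$ with constant charge, and such a path is constant. Now apply Proposition 4.3.

*Independence of $T$.* By Whitehead's uniqueness theorem [Wh], two adapted triangulations have a common linear subdivision after a piecewise smooth isotopy fixed on $M$ and near $B$. Along an isotopy one value of $k$ works throughout and the charge is constant, so the result is constant.

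It remains to compare $T$ and $T'$ when they have a common subdivision and the same stars. On a common subdivision of $T_k$ and $T_k'$, consider the two sets of inherited data. They agree inside the stars. Elsewhere, the two families of Lemma 3.1 converge uniformly to the given family as $k\to\infty$.

For large $k$, their affine interpolation therefore gives triangle data for all complex $t$ with $|t|<2$. By Lemma 2.2(a) and Lemma 2.1, the stability conditions at $t=0$ and $t=1$ have distance at most $1/\pi$. Their restrictions to $\mathcal F(S,M)$ have the same charge, so they agree. Proposition 4.3 completes the proof. ∎

Convexity was used only to forget boundary vertices. Without it, we still get a stability condition when all boundary vertices of $T_k$ are marked.

### Networks

Fix a metric on $S$. Let $\mathcal K$ be the closure, over $S\setminus B$, of the set of pairs $(\xi,\gamma)$, where $\xi$ is a unit tangent vector and $\gamma=[E]/|Z_\xi(E)|$ for a $\sigma_\xi$-semistable object $E$.

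**Theorem C.** *(1) Let $G$ be a spine contained in the edges of an adapted triangulation. The stability condition of Theorem A can be realised on $G$ with the following property. If $X_e\in\mathcal P_{\sigma_\xi}(I)$ for every edge $e$ and every $\xi$ tangent to $e$, then $X\in\mathcal P(I)$.*

*(2) Suppose the family is holomorphic and $X$ is semistable of phase $\phi$. There is a positive measure $\mathfrak m$ on $\mathcal K$, of mass at most $|Z(X)|$ and supported where $Z_\xi(\gamma)=e^{i\pi\phi}$, such that*
$$\int_{[X]}\eta=\int_{\mathcal K}\eta_\xi(\gamma)\,d\mathfrak m$$
*for every closed $\operatorname{Hom}(\Lambda,\mathbb R)$-valued one-form $\eta$ vanishing near $B$.*

*Proof.* (1) Since $H_2(S,G)=0$, we can collapse all triangles of $T_k$ without removing an edge of $G$. What remains is $G$ with trees attached, and the labels on these trees vanish. Apply Corollary 2.7 to the labels, and then $(*)$ to each collapse.

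(2) Let $\mathcal V$ be the space of real closed forms that equal $\operatorname{Re}(cZ)$ near $B$ for some constant $c$. We claim that
$$\Big|\int_{[X]}\eta\Big|\le|Z(X)|\,\sup_{\mathcal K}|\eta|\qquad(\eta\in\mathcal V).\tag{5.2}$$

Assume $\sup|\eta|\le1$. Locally write $Z=Z_0\,dz$ and $\eta=A\,dz+\bar A\,d\bar z$. Then $2|A|\le|Z_0|$ on semistable objects. Apply (S2) as in the proof of (†). It shows that the charges $Z_0+sA+s'\bar A$ lift for $|s|,|s'|<1$, and that this inequality persists.

Hence $|s\bar A|\le\frac{|s|}{2-|s|}|Z_0+sA|$ on semistable objects. By Lemma 2.1, $Z+s\eta$ defines a positive family. Near $B$ it differs from the original family by an element of $\widetilde{GL}{}_2^+(\mathbb R)$, which preserves smallness.

For $r<1$, a single $T_k$ therefore works for all $|s|\le r$. Theorem 4.2 lifts this disc, with all boundary vertices marked. Applying Lemma 2.2(a) and letting $r\to1$ gives (5.2).

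We finish with the Hahn–Banach argument of Sullivan [Su]. Each $\eta\in\mathcal V$ is an odd function of $\gamma$, so $\sup|\eta|=\sup\eta$. By (5.2), integration over $[X]$ is represented by a positive measure of mass $|Z(X)|$ on the Stone–Čech compactification of $\mathcal K$. Testing against $\operatorname{Re}(e^{-i\pi\phi}Z)\le1$ shows that the measure is supported where this function equals $1$.

Restrict the measure to $\mathcal K$. By the support property, forms vanishing near $B$ have compact support on $\mathcal K$, so their integrals are unchanged. ∎

## 6. Proof of Theorem B

Let $\mathcal E$ be the 2-Calabi–Yau category generated by an ADE configuration of spherical objects $S_i$. Its Grothendieck group is the root lattice. Stable objects have root classes, because the Euler form is even and positive definite, and $\chi(E,E)\le2$ for stable $E$.

We use the following results of Bridgeland [Br2] and Brav–Thomas [BT]. A component $\operatorname{Stab}^\circ\mathcal E$ covers $\mathfrak h^{\rm reg}/W$, and its deck group is the braid group acting by spherical twists. Over a chamber where no root has real charge, the heart is a braid translate of the standard heart. Its simple objects are spherical and represent the simple roots. Crossing a wall applies the twist in the corresponding simple object, or its inverse.

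**The family.** Fix a nowhere vanishing holomorphic vector field $\nu$ on $C\setminus D$. For $u\in\mathcal B$, let $B$ be the zero set of the discriminant. Lift the map
$$\lambda_u(\nu):C\setminus(D\cup B)\to\mathfrak h^{\rm reg}/W$$
to $\operatorname{Stab}^\circ\mathcal E$. The source has free fundamental group, so the monodromy defines a local system of categories. Extend it to all tangent lines by letting a half-turn act by $[1]$. The lift then becomes a holomorphic family with $Z=\lambda_u$.

**Branch points.** At $b\in B$, take the centred coordinate $z$ with $\nu=\partial_z$. Exactly one pair of roots $\pm\alpha$ vanishes at $b$. The charge of $\alpha$ is $\sqrt z$ times a unit in $\mathbb C\{\sqrt z\}$. The charge of every other root is a unit.

Rotate so that no other root has real charge at $b$. For small $z$ with $Z(\alpha)$ non-real, one of $\pm\alpha$ is the positive root with the smallest imaginary part. It is therefore simple, and is represented by a stable spherical object $S_b$.

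A loop around $b$ crosses only the wall of $\alpha$, and crosses it once. So $S_b$ stays semistable, its phase increases by $1$, and the monodromy is the inverse twist. This twist is $\operatorname{cone}(\mathrm{id}\to FF^L)[-1]$, where $F=-\otimes S_b:D^b(\mathbb C)\to\mathcal E$. The radial line makes two further half-turns, which contribute $[2]$. Thus we have a schober in the sense of §3.

By Lemma 2.1, on a sector of angle $\pi/3$ and radius $R$ the family $\sigma_\nu$ has diameter at most $\frac16+O(\sqrt R)$. Each corner of an equilateral triangle raises phases by $\frac13$. So a sufficiently small star of six equilateral triangles satisfies (5.1) with $\epsilon=\frac1{12}$.

For a radial edge $e$, Corollary 2.7 puts the $\sigma_e$-phases of $S_b$ in an interval of length $<1$. Give $\mathbb C\in D^b(\mathbb C)$ the charge $Z_e(S_b)$ and the corresponding phase in this interval. This defines $F^*\sigma_e$. Hence the family is tame.

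**Poles.** At a point of $D$ of multiplicity $m$, fix a coordinate $w$. Then $\lambda_u=(h\,w^{-m}+\cdots)\,dw$ with $h\in\mathfrak h^{\rm reg}$. Let $S$ be the complement of the discs $|w|<\epsilon$.

Along the boundary circle $w=\epsilon e^{-i\theta}$, the charge of each root on the tangent vector turns at rate $m-1+O(\epsilon)$. If $m\ge2$, Lemma 2.1 gives convexity.

If $m=1$, write $\lambda_u=h\,dw/w+dg$ with $g(0)=0$. Replace $\lambda_u$ by
$$\lambda_u-d\big(\chi(|w|/\epsilon)\,g\big),$$
where $\chi$ is a fixed cutoff equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. The correction is bounded, while every root has size of order $1/\epsilon$ on its support in $S$. So the modified form lifts to $\operatorname{Stab}^\circ\mathcal E$, and each root still maps tangent planes to $\mathbb C$ preserving orientation.

By Lemma 2.1, the modified family is positive. It is constant along the boundary, hence convex. Its periods are unchanged.

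Theorem A now gives a stability condition $\sigma_u$ on $\mathcal F_u=\mathcal F(S,\varnothing)$. Varying $\epsilon$ gives a path with constant charge, so $\sigma_u$ does not depend on $\epsilon$.

**Variation.** All these estimates are locally uniform in $u$. For $u'$ near $u$, move the triangulation by a diffeomorphism close to the identity that translates the stars to the new branch points. This identifies the schobers, and the triangle data vary continuously. By Theorem 4.2, $u'\mapsto\sigma_{u'}$ is a continuous local lift of the period map.

Over $\widetilde{\mathcal B}$, identify all the lattices by parallel transport. Consider the set of pairs $(u,\sigma)\in\widetilde{\mathcal B}\times\operatorname{Stab}(\mathcal F_{u_0})$ for which there is a class-preserving equivalence $(\mathcal F_{u_0},\sigma)\simeq(\mathcal F_u,\sigma_u)$.

Over each connected neighbourhood as above, every such pair lies on a section defined on the whole neighbourhood. By (S1), two sections that meet coincide. So these pairs form a non-empty covering space of $\widetilde{\mathcal B}$, which has a global section. The section is holomorphic because the periods are. ∎
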